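# Existence of Haar Systems on Groupoids and Hypergroupoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a second countable locally compact hypergroupoid has a Haar system if and only if its product satisfies a weak continuity condition. In particular, every second countable locally compact Hausdorff groupoid with open range map has a Haar system, as conjectured by A. Deitmar. It follows that J. Renault's theorem on spatial hypergroupoids holds for every proper action, without any assumption about measures.

*Key words:* groupoids; hypergroupoids; Haar systems; proper actions; hypergroups

## 1 Introduction

The harmonic analysis of a locally compact group begins with an existence theorem for an invariant measure. For groupoids and their generalizations, the invariant measures have had to be supplied as data. When J. Renault introduced locally compact hypergroupoids in [11], following his work with R.D. Holkar [5], his main result [11, Theorem 4.5] was that $(X*X)/G$ is a hypergroupoid with Haar system whenever $X$ is a proper $G$-space, the groupoid $G$ has a Haar system, and $X$ has a continuous equivariant system of measures. D. Williams [17] then showed that the first assumption about measures implies the second. It remained to decide whether the first is needed and, more generally, which hypergroupoids have a Haar system. We answer both questions.

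For groupoids the problem is an old one. A. Seda [13] showed that the range map must be open. This condition is known to be sufficient for étale groupoids, Lie groupoids, group bundles [10, Lemma 1.3], transitive groupoids [12, 17] and proper principal groupoids [1, 17]. Existence is also preserved by equivalence [17] and by certain extensions [4]. Williams asked whether openness is always sufficient. A. Deitmar [4] gave counterexamples which are not second countable and conjectured a positive answer in the second countable case; see [3] for a more recent account. In a related direction, Y. Ishiki [6] has constructed a continuous isometry-invariant choice of measures on compact metric spaces.

For hypergroups, R. Jewett [7] and R. Spector [14] obtained a subinvariant measure in general, and a Haar measure in the compact, discrete and commutative cases. General existence is asserted in a preprint of Yu. Chapovsky [2], which we discuss in Section 5.2 and do not use.

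Our main result is Theorem 2.4, which characterizes the hypergroupoids admitting a Haar system. Section 2 contains its statement and the proof of necessity. In Section 3 we study the covering numbers of Haar and Weil [16], which Jewett and Spector also used. We show that they vary continuously over the unit space and that their limits satisfy the adjoint property. The main difficulty is to obtain a limit which is still continuous, since Haar systems are far from unique. This is done in Section 4, by correcting the covering numbers with a weight at each change of scale. Section 5 treats groupoids, spatial hypergroupoids and hypergroups, and settles two questions about the axioms raised in [11].

As in [11], locally compact spaces are Hausdorff and second countable, except in Section 5.2. Functions are real-valued and measures are positive, unless stated otherwise. We write $C_c^+(Y)$ for the nonnegative elements of $C_c(Y)$, $\|f\|$ for the supremum norm, $\nu(f)$ for an integral and $\|\nu\|$ for a total mass. By Tietze's theorem, a function of class $C_c^+$ on a closed subset of $Y$ extends to an element of $C_c^+(Y)$.

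## 2 Hypergroupoids and Haar systems

### 2.1 Previous definitions

We write $\bar x$ for the involution denoted by $x^*$ in [11], and put $\check f(x)=f(\bar x)$.

**Definition 2.1** ([11, Definition 4.1]). A *locally compact hypergroupoid* consists of a locally compact space $H$, a closed subspace $H^{(0)}$, continuous open retractions $r,s:H\to H^{(0)}$, a continuous involution with $r(\bar x)=s(x)$, and a probability measure $x*y$ for each pair with $s(x)=r(y)$. With the notation $H^u=r^{-1}(u)$ and $f(x*y)=\int f\,d(x*y)$, the axioms are:

- (H1) $\operatorname{supp}(x*y)$ is compact, and its points have range $r(x)$ and source $s(y)$;
- (H2) $\int f(x*t)\,d(y*z)(t)=\int f(t*z)\,d(x*y)(t)$ for $f\in C_c(H)$;
- (H3) $r(x)*x=x*s(x)=\delta_x$;
- (H4) the involution carries $x*y$ to $\bar y*\bar x$;
- (H5) $\operatorname{supp}(x*y)$ meets $H^{(0)}$ exactly when $x=\bar y$;
- (H6) given $f\in C_c(H)$ and $\varepsilon>0$, there is a neighborhood $U$ of $H^{(0)}$ such that $|f(x)-f(\bar y)|\le\varepsilon$ whenever $\operatorname{supp}(x*y)$ meets $U$;
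- (H7) the formula $L_xf(y)=f(\bar x*y)$ defines a map $L_x:C_c(H^{s(x)})\to C_c(H^{r(x)})$.

Functions on $H$ are restricted to fibers without comment. For a family $\lambda=(\lambda^u)$ of Radon measures on the fibers $H^u$, we denote by $\lambda(f)$ the function $u\mapsto\lambda^u(f)$, and we put
$$f*g(x)=\lambda^{r(x)}(f\,L_x\check g)=\int f(y)\,g(\bar y*x)\,d\lambda^{r(x)}(y).$$

**Definition 2.2** ([11, Definition 4.3]). The family $\lambda$ is a *Haar system* if $\operatorname{supp}\lambda^u=H^u$ for all $u$ and, for all $f,g\in C_c(H)$:

- (S1) $\lambda(f)$ is continuous;
- (S2) $\lambda^{r(x)}(f\,L_xg)=\lambda^{s(x)}(g\,L_{\bar x}f)$ for all $x\in H$;
- (S3) $f*g\in C_c(H)$.

We have made the customary support condition explicit, as in [5, 17]; otherwise the zero family would qualify. Condition (S2) is the *adjoint property*. Letting $f$ increase to $1$ in it gives *left invariance*: $\lambda^{r(x)}(L_xg)=\lambda^{s(x)}(g)$.

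### 2.2 Continuity in the mean

The product of a hypergroupoid with Haar system need not be continuous [11, Remark 4.2]. The condition we need allows one factor to be spread out into a probability measure.

For $A,B\subset H$, let $A*B$ be the union of the sets $\operatorname{supp}(x*y)$ over composable $x\in A$, $y\in B$. For a finite measure $\nu$ on $H^u$ and $f\in C_c(H)$, put
$$L_\nu f(y)=\int L_xf(y)\,d\nu(x),\qquad y\in H^u.$$
By dominated convergence, $L_\nu f\in C_0(H^u)$.

Let $u_n\to u$ in $H^{(0)}$. Functions $g_n$ on $H^{u_n}$ are said to *converge* to a function $g$ on $H^u$ if $g_n(y_n)\to g(y)$ whenever $y_n\in H^{u_n}$ and $y_n\to y$. Since $r$ is open, every $y\in H^u$ is such a limit, so this notion passes to subsequences. If $h$ is a continuous extension of $g$ to $H$, convergence means that $\sup_{D\cap H^{u_n}}|g_n-h|\to0$ for every compact $D\subset H$.

**Definition 2.3.** A locally compact hypergroupoid is *continuous in the mean* if:

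- (M1) $A*B$ is relatively compact whenever $A$ and $B$ are compact;
- (M2) for every $x\in H$ and every sequence of units $u_n\to r(x)$, there are probability measures $\mu_n$ on $H^{u_n}$ such that $L_{\mu_n}f$ converges to $L_xf$ for all $f\in C_c(H)$.

**Theorem 2.4.** *A second countable locally compact hypergroupoid has a Haar system if and only if it is continuous in the mean.*

Assume (M2), and let $\nu$ be a finitely supported measure on $H^u$ and $u_n\to u$. By linearity, there are measures $\nu_n$ on $H^{u_n}$ of mass $\|\nu\|$ such that $L_{\nu_n}f$ converges to $L_\nu f$ for all $f\in C_c(H)$. We say that $(\nu_n)$ *follows* $\nu$. Evaluating at the units gives $\nu_n(f)=L_{\nu_n}\check f(u_n)\to\nu(f)$. As the masses are equal, $\nu_n(h)\to\nu(h)$ for every bounded continuous $h$.

### 2.3 Elementary properties

In this subsection $H$ is any locally compact hypergroupoid. By (H4), $L_xf(y)=L_y\check f(x)$. This function of $(x,y)\in H^u\times H^u$ is therefore separately continuous, hence Borel. Fubini's theorem gives, for finite measures on $H^u$,
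$$\mu(L_\nu f)=\nu(L_\mu\check f).\tag{2.1}$$
For a finite measure $\nu$ on $H^{s(x)}$, the formula $(x*\nu)(f)=\nu(L_{\bar x}f)$ defines a measure of the same mass on $H^{r(x)}$. From (H2), (H4) and (H1) we get
$$L_xL_\nu f=L_{x*\nu}f,\qquad L_x\big((w\circ s)f\big)=(w\circ s)L_xf\quad\text{for } w\in C(H^{(0)}).\tag{2.2}$$

**Lemma 2.5.** *If $z\in\operatorname{supp}(x*y)$, then $y\in\operatorname{supp}(\bar x*z)$.*

*Proof.* Let $f\in C_c^+(H)$ with $f(y)>0$. By (H6) applied to $\check f$, there is a neighborhood $U$ of $H^{(0)}$ such that $\check f(t)>0$ whenever $\operatorname{supp}(t*y)$ meets $U$. Take $k\in C_c^+(H)$ supported in $U$ with $k(s(z))>0$. By (H5), the continuous function $L_zk$ is positive at $z$. Hence
$$0<\int k(\bar z*t)\,d(x*y)(t)=\int k(t*y)\,d(\bar z*x)(t).$$
So $\check f>0$ on a set of positive measure for $\bar z*x$, and $f(\bar x*z)=\check f(\bar z*x)>0$. ∎

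In particular,
$$L_xf(y)\ne0\quad\Longrightarrow\quad y\in\{x\}*\operatorname{supp}f\ \text{ and }\ x\in\{y\}*\operatorname{supp}\check f.\tag{2.3}$$

Let $\mathcal V$ be the set of open neighborhoods of $H^{(0)}$ which are stable under the involution. For $V\in\mathcal V$ and a bounded function $f$, defined on $H$ or on one fiber $H^u$, put
$$\omega(f,V)=\sup\big\{|f(x)-f(y)| : r(x)=r(y),\ \operatorname{supp}(\bar x*y)\cap V\neq\emptyset\big\}.$$
If $f$ is continuous with compact support, (H6) shows that $\omega(f,V)\to0$ as $V$ decreases. For $v\in V$, Lemma 2.5 gives the first of the following inequalities, and the involution gives the second:
$$|f(x*v)-f(x)|\le\omega(f,V),\qquad |L_vf-f|\le\omega(\check f,V)\ \text{ on }H^{r(v)}.\tag{2.4}$$

**Lemma 2.6.** *Let $\nu$ be a finite measure on $H^u$ and $f\in C_c(H)$. Then $L_\nu f$ is a uniform limit of functions $L_{\nu'}f$, where $\nu'$ has finite support contained in $\operatorname{supp}\nu$ and $\|\nu'\|=\|\nu\|$.*

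*Proof.* We may assume that $\|\nu\|=1$. For every finite signed measure $\sigma$ on $H^u$,
$$\sigma(L_\nu f)=\int\sigma(L_xf)\,d\nu(x)\le\sup_{x\in\operatorname{supp}\nu}\sigma(L_xf).$$
By the Hahn–Banach theorem, $L_\nu f$ lies in the closed convex hull of these $L_xf$ in $C_0(H^u)$. ∎

### 2.4 Necessity of the condition

**Proposition 2.7.** *A locally compact hypergroupoid with a Haar system $\lambda$ is continuous in the mean.*

*Proof.* Let $f,g\in C_c^+(H)$ be positive on the compact sets $A$ and $B$ respectively. Let $z\in\operatorname{supp}(x*y)$ with $x\in A$ and $y\in B$. By Lemma 2.5, $L_z\check g(x)=g(\bar x*z)>0$. Thus $fL_z\check g$ is positive at $x$, and $f*g(z)>0$. Therefore $A*B$ lies in the compact set $\operatorname{supp}(f*g)$, which proves (M1).

Let now $x\in H^u$ and $u_n\to u$. Choose a uniformly dense sequence $(f_i)$ in $C_c(H)$, and extensions $h_i\in C_c(H)$ of $L_xf_i$. Consider the convex set of $e\in C_c^+(H)$ with $\lambda^u(e)=1$. It contains a sequence whose supports shrink to $x$. Along this sequence, $e*f_i(y)=\lambda^u(e\,L_y\check f_i)$ tends to $L_xf_i(y)$ for each $y\in H^u$ and is bounded by $\|f_i\|$. The convergence is therefore weak in $C_0(H^u)$. Mazur's lemma in $C_0(H^u)^j$ gives an element $e_j$ of our convex set such that $|e_j*f_i-h_i|<1/j$ on $H^u$ for all $i\le j$.

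By (S1) and (S3), for $v$ in a neighborhood $O_j$ of $u$ the probability measure $\mu_{j,v}=e_j\lambda^v/\lambda^v(e_j)$ is defined and satisfies
$$|L_{\mu_{j,v}}f_i-h_i|\le 2/j\quad\text{on }H^v,\qquad i\le j.$$
Choose $j(n)\to\infty$ such that $u_n\in O_{j(n)}$ for large $n$, and put $\mu_n=\mu_{j(n),u_n}$ for these $n$. Then (M2) holds for each $f_i$, and by density for every $f$. ∎

## 3 Covering functionals

### 3.1 Definition and first properties

**Definition 3.1.** Let $k\in C_c^+(H)$ and $w\in C_c^+(H^{(0)})$, with $k\le1$ and $k>0$ on $\operatorname{supp}w$. A finite measure $\nu$ on $H^u$ *covers* $f\in C_c^+(H^u)$ if
$$(w\circ s)f\le L_\nu k\quad\text{on }H^u.$$
The *covering functional* $N$ of the pair $(k,w)$ is given by
$$N^u(f)=\inf\{\|\nu\|:\nu\text{ covers }f\}.$$
We say that $N$ has *mesh* $V\in\mathcal V$ if $k$ vanishes outside $V$.

For $f\in C_c^+(H)$, we write $N(f)$ for the function $u\mapsto N^u(f)$. If $c\geq 0$ is continuous on $H^{(0)}$, we denote by $c\cdot N$ the covering functional of $(k,cw)$. It has the same mesh as $N$, and $(c\cdot N)(f)=N((c\circ s)f)$.

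Let $f\in C_c^+(H)$ and $D=H^u\cap\operatorname{supp}f\cap s^{-1}(\operatorname{supp}w)$. By (H5), $L_xk(x)>0$ for $x\in D$. By compactness, there is a finitely supported $\nu_0$ with $L_{\nu_0}k\ge1$ on $D$. Hence $N^u(f)$ is finite. Adding a small multiple of $\nu_0$ to a cover and applying Lemma 2.6, we see that
$$N^u(f)=\inf\{\|\nu\|:\nu\text{ has finite support and }L_\nu k>(w\circ s)f\text{ on }D\}.\tag{3.1}$$
It is clear that $N^u$ is increasing, subadditive and positively homogeneous. Since $k\le1$, we also have $N^u(f)\ge w(u)f(u)$.

**Lemma 3.2.** *Let $N$ be a covering functional.*

(i) *If $\nu$ covers $f\in C_c^+(H^{s(x)})$, then $x*\nu$ covers $L_xf$. Consequently, for $f\in C_c^+(H)$ and finitely supported $\mu$ on $H^u$,*
$$N^u(L_\mu f)\le\mu(N(f)\circ s).\tag{3.2}$$

(ii) *Suppose that $N$ has mesh $V$, that $\nu$ covers $f\in C_c^+(H^u)$, and that $h\ge0$ is bounded and continuous on $H^u$. Then*
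$$N^u(hf)\le\nu(h)+\omega(h,V)\|\nu\|,\tag{3.3}$$
$$\nu(h)\le N^u(hf)+\omega(h,V)\|\nu\|+\|h\|\big(\|\nu\|-N^u(f)\big).\tag{3.4}$$

*Proof.* The first assertion of (i) follows from (2.2). It gives $N^{r(x)}(L_xf)\le N^{s(x)}(f)$, and (3.2) follows by sublinearity.

For (ii), note that $L_xk(y)>0$ implies $h(y)\le h(x)+\omega(h,V)$. So the measure $(h+\omega(h,V))\nu$ covers $hf$, which proves (3.3). Applying (3.3) to $\|h\|-h$, we obtain
$$\|h\|N^u(f)\le N^u(hf)+N^u\big((\|h\|-h)f\big)\le N^u(hf)+\|h\|\|\nu\|-\nu(h)+\omega(h,V)\|\nu\|.$$
This is (3.4). ∎

### 3.2 The adjoint property

Inequality (3.2) alone would only give subinvariant limits. However, (3.3) and (3.4) also locate the mass of an almost optimal cover. This yields an inequality which is reversed by a symmetry, and is therefore an equality.

**Proposition 3.3.** *Let $(N_j)$ be a net of covering functionals of meshes $V_j$. Suppose that for all $f\in C_c^+(H)$ and $u\in H^{(0)}$, we have $\omega(f,V_j)\to0$ and $N_j^u(f)$ has a finite limit $\lambda^u(f)$. Then each $\lambda^u$ is a Radon measure on $H^u$, and $\lambda$ satisfies* (S2).

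*Proof.* Let $N$ have mesh $V$, let $f,g\in C_c^+(H)$, and let $F\in C_c^+(H)$ equal $1$ on their supports. Take a cover of $F$ on $H^u$. Apply (3.3) with $h=f$ and $h=g$, and (3.4) with $h=f+g$. Letting the mass of the cover tend to $N^u(F)$ gives
$$N^u(f)+N^u(g)\le N^u(f+g)+2\big(\omega(f,V)+\omega(g,V)\big)N^u(F).$$
Hence the sublinear functional $\lambda^u$ on $C_c^+(H^u)$ is additive, and it defines a Radon measure.

Next let $x\in H$, and let $\nu$ cover $g$ on $H^{s(x)}$. Then $x*\nu$ covers $L_xg$, and (3.3) gives
$$N^{r(x)}(f\,L_xg)\le\nu(L_{\bar x}f)+\omega(f,V)\|\nu\|.$$
We estimate $\nu(L_{\bar x}f)$ by (3.4) and let $\|\nu\|$ tend to $N^{s(x)}(g)$:
$$N^{r(x)}(f\,L_xg)\le N^{s(x)}(g\,L_{\bar x}f)+\big(\omega(f,V)+\omega(L_{\bar x}f,V)\big)N^{s(x)}(g).$$
Since $L_{\bar x}f$ extends to an element of $C_c^+(H)$, the last term tends to $0$ along the net. Thus
$$\lambda^{r(x)}(f\,L_xg)\le\lambda^{s(x)}(g\,L_{\bar x}f).$$
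Replacing $(x,f,g)$ by $(\bar x,g,f)$ gives the opposite inequality. ∎

### 3.3 Continuity

From here to the end of Section 4, $H$ is continuous in the mean.

**Proposition 3.4.** *For every covering functional $N$ and every $f\in C_c^+(H)$, the function $N(f)$ belongs to $C_c^+(H^{(0)})$.*

*Proof.* The function $N(f)$ vanishes outside $r(\operatorname{supp}f)$. Put $g=(w\circ s)f$ and let $u_n\to u$.

Let $\nu$ be as in (3.1) and let $(\nu_n)$ follow $\nu$. Then $\nu_n$ covers $f$ for large $n$. Otherwise, along a subsequence, there would be points $y_n\in H^{u_n}$ with $g(y_n)>L_{\nu_n}k(y_n)$ converging to some $y\in D$. This would give $g(y)\ge L_\nu k(y)$, a contradiction. Hence $\limsup N^{u_n}(f)\le N^u(f)$.

For lower semicontinuity, pass to a subsequence such that $N^{u_n}(f)$ tends to its lower limit $\ell$. Choose covers $\nu_n$ of $f$ on $H^{u_n}$ with $\|\nu_n\|\to\ell$. By (2.3), we may assume that they are carried by the closure of $\operatorname{supp}f*\operatorname{supp}\check k$, which is compact by (M1). After a further extraction, they converge weakly to a measure $\nu$ on $H^u$ of mass $\ell$. Let $y\in H^u$ and let $(\mu_n)$ follow $\delta_y$. By (2.1),
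$$\mu_n(g)\le\mu_n(L_{\nu_n}k)=\nu_n(L_{\mu_n}\check k).$$
The left side tends to $g(y)$. The functions $L_{\mu_n}\check k$ converge to $L_y\check k$ and the $\nu_n$ are carried by one compact set, so the right side tends to $\nu(L_y\check k)=L_\nu k(y)$. Thus $\nu$ covers $f$, and $N^u(f)\le\ell$. ∎

## 4 Construction of the Haar system

A *bound* is any function $B:C_c^+(H)\to[0,\infty)$. We say that $N$ is *bounded by* $B$ if $\|N(f)\|\le B(f)$ for all $f$.

### 4.1 Normalization

On a group, one normalizes covering numbers by dividing them by a constant. Here they may grow at unrelated rates in different parts of a single fiber. We shall instead increase the weight wherever the mass is too small, and stop wherever it is large enough. The procedure resembles the multiplicative updates used for packing problems, for example in [8].

**Proposition 4.1.** *Let $\varphi\in C_c^+(H)$ be positive on a compact set $K\subset H^{(0)}$. There is a bound $B_0$ with the following property. For every $V\in\mathcal V$, there is a covering functional $M$ of mesh $V$, bounded by $B_0$, with $M(\varphi)\ge1$ on $K$.*

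*Proof.* We may multiply $\varphi$ by a constant, so we assume that $\varphi>2$ on $K$. Choose $W\in\mathcal V$ with $\omega(\check\varphi,W)\le1$. Choose $q\in C_c^+(H)$ with $q\le1$, positive on $K$ and vanishing outside $W\cap\{\varphi>2\}$. By (2.4),
$$q(y)>0\quad\Longrightarrow\quad q\le L_y\varphi\ \text{ on }H^{r(y)}.\tag{4.1}$$
Choose $\theta\in C_c^+(H^{(0)})$, equal to $1$ on a compact neighborhood $K'$ of $K$ in $H^{(0)}$, such that $q>0$ on $\operatorname{supp}\theta$. Let $Q$ be the covering functional of $(q,\theta)$, and put $B_0(f)=4\|Q(f)\|$.

Now fix $V$. Choose $k\in C_c^+(H)$ with $k\le1$, positive on $K'$ and vanishing outside $V$. Choose $w_0\in C_c^+(H^{(0)})$ positive on $K$ and supported in $K'$. After rescaling $w_0$, the covering functional $M_0$ of $(k,w_0)$ satisfies $M_0(q)\le4$. Let $\chi:[0,\infty)\to[1,2]$ be continuous, equal to $2$ on $[0,1]$ and to $1$ on $[2,\infty)$. Define inductively
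$$w_{j+1}=(\chi\circ M_j(\varphi))\,w_j,$$
and let $M_{j+1}$ be the covering functional of $(k,w_{j+1})$. The weights are continuous by Proposition 3.4, and $M_j\le M_{j+1}\le2M_j$.

We claim that $M_j(q)\le4$ for all $j$. Assume this for $j$ and fix $u$. If $M_j^{s(y)}(\varphi)\ge2$ for every $y\in H^u$ with $q(y)>0$, then $(w_{j+1}\circ s)q=(w_j\circ s)q$ on $H^u$, so $M_{j+1}^u(q)=M_j^u(q)\le4$. Otherwise $M_j^{s(y)}(\varphi)<2$ for some such $y$, and (4.1) and (3.2) give
$$M_{j+1}^u(q)\le2M_j^u(L_y\varphi)\le2M_j^{s(y)}(\varphi)<4.$$
This proves the claim.

Let $\nu$ be a finitely supported cover of $f$ on $H^u$ for $Q$. Since $\theta=1$ on $\operatorname{supp}w_j$, the claim and (3.2) give
$$M_j^u(f)=M_j^u((\theta\circ s)f)\le M_j^u(L_\nu q)\le4\|\nu\|.$$
So every $M_j$ is bounded by $B_0$.

Finally, suppose that $M_j^u(\varphi)<1$ for some $u\in K$. Then the weight at $u$ was doubled at every earlier step, and
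$$1>M_j^u(\varphi)\ge w_j(u)\varphi(u)\ge2^j\min_Kw_0.$$
This is impossible for large $j$, and we take $M=M_j$ for such a $j$. ∎

### 4.2 Change of mesh

We shall replace a covering functional by a much finer one which takes almost the same values. This requires two estimates.

**Lemma 4.2.** *Let $N$ be a covering functional, $V\in\mathcal V$, and $\psi,\Phi\in C_c^+(H)$ with $\Phi\ge1$ on $\operatorname{supp}\psi$. Then*
$$\omega(N(\psi)\circ s,V)\le\omega(\check\psi,V)\,\|N(\Phi)\|.$$

*Proof.* Let $v\in V$. By (2.4), $\psi\le L_v\psi+\omega(\check\psi,V)\Phi$ on $H^{r(v)}$. By (3.2),
$$N^{r(v)}(\psi)-N^{s(v)}(\psi)\le\omega(\check\psi,V)\|N(\Phi)\|.$$
The same holds for $\bar v$. If $v\in\operatorname{supp}(\bar x*y)$, then $r(v)=s(x)$ and $s(v)=s(y)$, and the assertion follows. ∎

**Lemma 4.3.** *Let $M$ and $N$ be covering functionals, with $N$ of mesh $V$. Let $f,g,\psi,F\in C_c^+(H)$. Assume that $F\ge1$ on $\operatorname{supp}f$, and that $f(x)\le g(x*v)$ for all composable $x,v$ with $\psi(v)>0$. Then, for all $u$,*
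$$M^u\big(f\,(N(\psi)\circ s)\big)\le N^u\big(g\,(M(\check\psi)\circ s)\big)+\Big(\omega(\psi,V)M^u(F)+\omega\big(M(\check\psi)\circ s,V\big)\Big)N^u(g).$$

*Proof.* Let $\nu$ be a finitely supported cover of $g$ on $H^u$ for $N$, and let $x\in H^u$. By assumption, $f(x)\psi\le\psi\,L_{\bar x}g$ on $H^{s(x)}$. The measure $\bar x*\nu$ covers $L_{\bar x}g$, and $(\bar x*\nu)(\psi)=L_\nu\check\psi(x)$. Therefore (3.3) gives
$$f(x)N^{s(x)}(\psi)\le L_\nu\check\psi(x)+\omega(\psi,V)\|\nu\|F(x).$$
The factor $F(x)$ may be inserted because the left side vanishes outside $\operatorname{supp}f$. We apply $M^u$ to these functions of $x$ and use (3.2):
$$M^u\big(f\,(N(\psi)\circ s)\big)\le\nu\big(M(\check\psi)\circ s\big)+\omega(\psi,V)\|\nu\|M^u(F).$$
It remains to apply (3.4) with $h=M(\check\psi)\circ s$ and to let $\|\nu\|$ tend to $N^u(g)$. ∎

In the next statement, it is essential that $B'$ does not depend on $V'$.

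**Proposition 4.4.** *Let $B$ be a bound, $\mathcal F\subset C_c^+(H)$ a finite set and $\varepsilon>0$. There exist $V\in\mathcal V$ and a bound $B'$ with the following property. For every covering functional $N$ of mesh $V$ bounded by $B$, and every $V'\in\mathcal V$, there is a covering functional $N'$ of mesh $V'$ bounded by $B'$ such that*
$$\|N'(f)-N(f)\|\le\varepsilon\qquad\text{for all }f\in\mathcal F.$$

*Proof.* We first make the choices which depend only on $B$, $\mathcal F$ and $\varepsilon$. Let $D$ be the union of the supports of the elements of $\mathcal F$. Choose $F\in C_c^+(H)$ with $F\ge2$ on $D$, and $\eta>0$ with $\eta B(F)\le\varepsilon/2$. Choose $W\in\mathcal V$ such that $\omega(F,W)\le1$ and $\omega(f,W)\le\eta$ for $f\in\mathcal F$. Put
$$f_-=\max(f-\eta,0),\qquad f_+=f+\eta F.$$
By (2.4), for $f\in\mathcal F$, $v\in W$ and $s(x)=r(v)$,
$$f_-(x)\le f(x*v),\qquad f(x)\le f_+(x*v).\tag{4.2}$$
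Choose $\varphi=\check\varphi\in C_c^+(H)$ with $\varphi\le1$, positive on $K=s(D)$ and vanishing outside $W$. Choose $\Phi\in C_c^+(H)$ with $\Phi\ge1$ on $\operatorname{supp}\varphi$. Let $B_0$ be the bound given by Proposition 4.1 for $(\varphi,K)$, and put
$$B'=B(\varphi)B_0,\qquad C=1+B_0(\Phi)+B(\Phi).$$
Finally choose $V$ so small that $t=\omega(\varphi,V)$ satisfies, for all $f\in\mathcal F$,
$$Ct\,(B_0(F)+1)B(f_+)\le\varepsilon/2,\qquad Ct\,(B(F)+1)B_0(f)\le\varepsilon/2.\tag{4.3}$$

Let now $N$ and $V'$ be given. Proposition 4.1 provides $M$ of mesh $V\cap V'$, bounded by $B_0$, with $M(\varphi)\ge1$ on $K$. Put
$$b=\frac1{\max(M(\varphi),1)},\qquad\psi=(b\circ r)\varphi,\qquad N'=N(\check\psi)\cdot M.$$
Then $\check\psi=(b\circ s)\varphi\le\varphi$, so $N(\check\psi)\le B(\varphi)$. Hence $N'$ has mesh $V'$ and is bounded by $B'$. Moreover $M(\psi)=\min(M(\varphi),1)$ is at most $1$, and equals $1$ on $K$.

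Since $b\circ r\le 1$ is constant on each fiber $H^u$, we have $\omega(\psi,V)\le t$. Lemma 4.2 then gives
$$\omega(N(\check\psi)\circ s,V)\le tB(\Phi),\qquad\omega(M(\varphi)\circ s,V)\le tB_0(\Phi).$$
Both $b$ and $M(\psi)$ are $1$-Lipschitz functions of $M(\varphi)$, so
$$\omega(\check\psi,V)\le t+tB_0(\Phi),\qquad\omega(M(\psi)\circ s,V)\le tB_0(\Phi).$$
All these oscillations are at most $Ct$.

Let $f\in\mathcal F$. By (4.2), Lemma 4.3 applies to the functions $(f,f_+,\check\psi,F)$. With (4.3), it gives
$$N'(f)=M\big(f\,(N(\check\psi)\circ s)\big)\le N\big(f_+(M(\psi)\circ s)\big)+\frac\varepsilon2\le N(f_+)+\frac\varepsilon2\le N(f)+\varepsilon.$$
Since $M$ also has mesh $V$, we may exchange $M$ and $N$ in the lemma and apply it to $(f_-,f,\psi,F)$:
$$N(f_-)=N\big(f_-(M(\psi)\circ s)\big)\le M\big(f\,(N(\check\psi)\circ s)\big)+\frac\varepsilon2=N'(f)+\frac\varepsilon2.$$
As $f\le f_-+\eta F$, we conclude that $N(f)\le N'(f)+\varepsilon$. ∎

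### 4.3 Construction of the measures

We now proceed by successive uniform approximations, as in the proof of Michael's selection theorem [9].

**Proposition 4.5.** *There is a family $\lambda$ of Radon measures with $\operatorname{supp}\lambda^u=H^u$ which satisfies* (S1) *and* (S2).

*Proof.* By second countability, there is a sequence $(f_i)$ in $C_c^+(H)$ with the following property: for each $f\in C_c^+(H)$ there is an index $l$ such that, for every $\delta>0$, some $f_i$ satisfies
$$|f-f_i|\le\delta f_l.\tag{4.4}$$

Fix $\varphi$ and $K$ as in Proposition 4.1, and let $B_1$ be the bound it provides. Given $B_n$, apply Proposition 4.4 to $B_n$, $\{\varphi,f_1,\dots,f_n\}$ and $\varepsilon=2^{-n-1}$. This gives a neighborhood $V_n$ and a bound $B_{n+1}$. Shrinking $V_n$ preserves its property, so we may assume that $\omega(f_i,V_n)\le1/n$ for $i\le n$. By (4.4), $\omega(f,V_n)\to0$ for every $f\in C_c^+(H)$.

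Choose $N_1$ of mesh $V_1$, bounded by $B_1$, with $N_1(\varphi)\ge1$ on $K$. Proposition 4.4 then gives successively $N_{n+1}$ of mesh $V_{n+1}$, bounded by $B_{n+1}$, with
$$\|N_{n+1}(f)-N_n(f)\|\le2^{-n-1}\qquad\text{for }f\in\{\varphi,f_1,\dots,f_n\}.$$
Each sequence $(N_n(f_i))_n$ converges uniformly and is in particular bounded. By (4.4), $|N_n(f)-N_n(f_i)|\le\delta N_n(f_l)$. Hence $N_n(f)$ converges uniformly for every $f\in C_c^+(H)$. By Propositions 3.3 and 3.4, the limit is a family of Radon measures satisfying (S1) and (S2). Its value on $\varphi$ is at least $1/2$ on $K$.

To obtain full supports, choose a sequence $(\varphi_j)$ in $C_c^+(H)$ such that, for every unit $u$ and every neighborhood $O$ of $u$ in $H$, some $\varphi_j$ is supported in $O$ and equals $1$ at $u$. Let $\lambda_j$ be the family just constructed for $\varphi_j$ and $K_j=H^{(0)}\cap\{\varphi_j=1\}$. Choose $c_j>0$ with $c_j\|\lambda_j(f_i)\|\le2^{-j}$ for $i\le j$. By (4.4), the series
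$$\lambda(f)=\sum_jc_j\lambda_j(f)$$
converges uniformly for all $f\in C_c^+(H)$. So $\lambda$ satisfies (S1) and (S2), and $u\in\operatorname{supp}\lambda^u$ for every unit $u$.

Finally, let $f\in C_c^+(H)$ and $f(x)>0$. Then $L_{\bar x}f$ is positive at $s(x)$, so $\lambda^{r(x)}(f)=\lambda^{s(x)}(L_{\bar x}f)>0$. Thus $\operatorname{supp}\lambda^u=H^u$. ∎

### 4.4 The convolution product

It remains to check (S3), which is not automatic because the product may be discontinuous. The following lemma holds in any locally compact hypergroupoid.

**Lemma 4.6.** *Let $\lambda$ be a left invariant family with full supports satisfying* (S1), *and let $V\in\mathcal V$.*

(i) *If $f,e\in C_c^+(H)$ and $e$ vanishes outside $V$, then*
$$\big|f*e-f\,(\lambda(\check e)\circ s)\big|\le\omega(f,V)\,(\lambda(\check e)\circ s).$$

(ii) *If $K\subset H^{(0)}$ is compact and $E$ is a neighborhood of $K$ in $H$, there is $e\in C_c^+(H)$ supported in $V\cap E$ such that $\lambda(\check e)\le1$, with equality on $K$.*

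*Proof.* For (i), we have $f*e(y)=\lambda^{r(y)}(fL_y\check e)$. The function $L_y\check e$ has integral $\lambda^{s(y)}(\check e)$, and $|f-f(y)|\le\omega(f,V)$ wherever it is nonzero. For (ii), choose $k\in C_c^+(H)$ supported in $V\cap E$ with $\lambda(\check k)\ge1$ on $K$, and put $e=k/(\max(\lambda(\check k),1)\circ s)$. ∎

*End of the proof of Theorem 2.4.* Let $\lambda$ be given by Proposition 4.5, and let $f,g\in C_c^+(H)$. By (2.3), $f*g$ vanishes outside the relatively compact set $\operatorname{supp}f*\operatorname{supp}g$. To prove its continuity, let $z_n\to z$, and put $u_n=r(z_n)$ and $u=r(z)$. By (2.3) and (M1), the functions $L_{z_n}\check g$ and $L_z\check g$ vanish outside one compact set $D$. Fix a compact neighborhood $E$ of $K=s(\operatorname{supp}f)$ in $H$, and a compact set $D'$ containing $\operatorname{supp}f*E$.

Let $0<\varepsilon<1$. Choose $V$ with $\omega(f,V)\le\varepsilon$ and $\omega(\check g,V)\le\varepsilon$, and take $e$ as in Lemma 4.6(ii). Then $|f*e-f|\le\varepsilon$. Lemma 2.6, applied to $f\lambda^u$, gives a finitely supported measure $\nu$ on $H^u\cap\operatorname{supp}f$ such that $|L_\nu e-f|\le2\varepsilon$ on $H^u$. Put $c=\lambda(e)$ and $g'=(c\circ r)g\in C_c^+(H)$. By left invariance,
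$$\nu(c\circ s)=\lambda^u(L_\nu e)\le C_1:=(\|f\|+2)\lambda^u(D'),$$
and $C_1$ does not depend on $\varepsilon$.

Let $x,y$ belong to a fiber $H^v$. By (S2),
$$\lambda^v(L_xe\;L_y\check g)=\lambda^{s(x)}(e\,L_{\bar x}L_y\check g).$$
For $t\in V\cap H^{s(x)}$, (2.2) gives $L_{\bar x}L_y\check g(t)=(L_tg)(\bar x*y)$. By (2.4), this differs from $L_xg(y)$ by at most $\varepsilon$. Since $c(s(x))L_xg=L_xg'$, we get
$$\big|\lambda^v(L_xe\;L_y\check g)-L_xg'(y)\big|\le\varepsilon\,c(s(x)).$$
Integrate in $x$ against a finite measure $\mu$ on $H^v$, and compare with $f*g(y)=\lambda^v(fL_y\check g)$. When $y$ is $z$ or one of the $z_n$, we obtain
$$|f*g(y)-L_\mu g'(y)|\le\|\lambda(\check g)\|\sup_{D\cap H^v}|f-L_\mu e|+\varepsilon\,\mu(c\circ s).\tag{4.5}$$

Let $(\nu_n)$ follow $\nu$. Then $L_{\nu_n}g'(z_n)\to L_\nu g'(z)$ and $\nu_n(c\circ s)\to\nu(c\circ s)$. Also $\limsup_n\sup_{D\cap H^{u_n}}|f-L_{\nu_n}e|\le2\varepsilon$. Applying (4.5) to $(\nu,z)$ and to $(\nu_n,z_n)$ gives
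$$\limsup_n|f*g(z_n)-f*g(z)|\le2\varepsilon\big(2\|\lambda(\check g)\|+C_1\big).$$
Since $\varepsilon$ is arbitrary, (S3) holds and $\lambda$ is a Haar system. The converse is Proposition 2.7. ∎

## 5 Examples and consequences

### 5.1 Groupoids and spatial hypergroupoids

Suppose that $H$ satisfies (M1) and that $(x,y)\mapsto f(x*y)$ is continuous for all $f\in C_c(H)$. Then (M2) holds with $\mu_n=\delta_{x_n}$, where $x_n\in H^{u_n}$ tends to $x$. So $H$ has a Haar system. In particular, Deitmar's conjecture is true.

**Theorem 5.1.** *Every second countable locally compact Hausdorff groupoid with open range map has a Haar system.*

*Proof.* Put $x*y=\delta_{xy}$ and $\bar x=x^{-1}$. All the axioms except (H6) are immediate. For (H6), it suffices to show that the set of products $xy$ with $|f(x)-f(y^{-1})|>\varepsilon$ has no unit in its closure. Suppose that such products $x_ny_n$ converge to a unit. One of $x_n$, $y_n^{-1}$ lies in $\operatorname{supp}f$. So, along a subsequence, one of them converges, and then the other has the same limit. This contradicts the continuity of $f$. The product is continuous and (M1) holds, so Theorem 2.4 applies. ∎

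Neither openness [13] nor second countability [4] can be omitted.

We can now remove both assumptions about measures from Renault's theorem. As in [11], the moment map of a $G$-space $X$ is a continuous open surjection onto $G^{(0)}$, and $X*X$ is the fibered product with the diagonal action.

**Theorem 5.2.** *Let $G$ be a locally compact groupoid with open range map and let $X$ be a proper $G$-space. Then $X$ has a continuous equivariant system of measures with full supports, and $(X*X)/G$ is a locally compact hypergroupoid with Haar system.*

*Proof.* By Theorem 5.1, $G$ has a Haar system. By [17, Proposition 2.5], every proper space of a second countable groupoid with Haar system has a continuous equivariant system $\alpha$ with full supports on the fibers of its moment map. Under these two conditions, [11, Theorem 4.5] states that $(X*X)/G$ is a locally compact hypergroupoid with Haar system. The measure $\lambda^{[x]}$ is the image of $\alpha^{r(x)}$ under the continuous surjection $y\mapsto[x,y]$, so it has full support. ∎

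**Remark 5.3.** These examples explain the form of (M2). The product is $[y,x]*[x,z]=\int\delta_{[\zeta y,z]}\,d\beta_x(\zeta)$, where $\beta_x$ is the normalized Haar measure of the stabilizer of $x$. Since stabilizers may jump, $\mu_n$ has to imitate the whole orbit of $y$ under this stabilizer, which a point mass cannot do in general.

### 5.2 Hypergroups

A hypergroup in the sense of Jewett [7] satisfies (H1)–(H7) and (M1); for (H6), see [7, Lemma 4.3B]. Since there is only one unit, (M2) holds with $\mu_n=\delta_x$. In this case Section 4 and second countability are not needed.

**Corollary 5.4.** *Every locally compact hypergroup has a left Haar measure.*

*Proof.* In Sections 2.3, 3.1 and 3.2, countability served only to justify Fubini's theorem and the elementary properties of $L_\nu f$ and $x*\nu$. These are standard for all hypergroups [7], where $f(x*y)$ is jointly continuous.

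Let $f,g\in C_c^+(H)$ be nonzero. If $g(v)>0$ and $x\in\operatorname{supp}(y*\bar v)$, then $L_xg(y)>0$ by Lemma 2.5. Hence $f\le L_\mu g$ for some finitely supported $\mu$, and $N(f)\le\|\mu\|N(g)$ for every covering functional $N$.

Fix a nonzero $f_0\in C_c^+(H)$. For each $V\in\mathcal V$, choose $N_V$ of mesh $V$ with $N_V(f_0)=1$. For each nonzero $f$, the numbers $N_V(f)$ stay in a compact subset of $(0,\infty)$. By Tychonoff's theorem, a subnet converges pointwise. By Proposition 3.3, its limit is a Radon measure satisfying (S2), and it has full support. Taking $f=1$ on $\{x\}*\operatorname{supp}g$ in (S2) gives left invariance. ∎

The statement of this corollary is the main assertion of Chapovsky's preprint [2]. It has since been quoted both as a theorem [15] and as an open problem [18]. In the proof of Lemma 2 of [2], the neighborhood which is to contain the support of a function $g$ is chosen by means of a function depending on $g$, and we do not see how to remove this dependence. The proof above is independent of [2].

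### 5.3 Remarks on the axioms

Continuity in the mean does not follow from Definition 2.1. Given any function $t:[0,1]\to(0,1]$, make $[0,1]\times\{e,a\}$ into a bundle of two-point hypergroups, with trivial involution and
$$a_u*a_u=t(u)\delta_{e_u}+(1-t(u))\delta_{a_u}.$$
Axioms (H1)–(H7) and (M1) hold. Left invariance reads $\lambda^u(\{e_u\})=t(u)\lambda^u(\{a_u\})$, so there is no Haar system when $t$ is discontinuous.

We end by confirming, for systems with full supports, the expectations expressed in [11, Remarks 4.2 and 4.4]. For hypergroups, (ii) is due to Jewett [7].

**Proposition 5.5.** *Let $H$ be a locally compact hypergroupoid.*

(i) *If $H$ has a Haar system and all the measures $x*y$ are point masses, then the product of the groupoid $H$ is continuous.*

(ii) *A left invariant family $\lambda$ with full supports which satisfies* (S1) *has the adjoint property.*

*Proof.* (i) Let $x_n\to x$ and $y_n\to y$, with $r(x_n)=r(y_n)=u_n$, and let $(\mu_n)$ follow $\delta_x$. The images of $\mu_n$ under $t\mapsto\bar ty_n$ and $t\mapsto\bar tx_n$ converge to the point masses at $\bar xy$ and $s(x)$. Hence there are $t_n\in H^{u_n}$ such that $\bar t_ny_n\to\bar xy$ and $v_n=\bar t_nx_n\to s(x)$. For $f\in C_c(H)$ we have $f(\bar x_ny_n)=L_{v_n}f(\bar t_ny_n)$, which tends to $f(\bar xy)$ by (2.4). Thus $\bar x_ny_n\to\bar xy$.

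(ii) Fix $x\in H$ and $f,g\in C_c^+(H)$, and let $h\in C_c^+(H)$ extend $g\,L_{\bar x}f$. For each $V\in\mathcal V$, take $e$ as in Lemma 4.6(ii) with $K=s(\operatorname{supp}g\cup\operatorname{supp}h)$, and put $c=\lambda(e)$. As $V$ decreases, $g*e\to g$ and $h*e\to h$ uniformly. The supports eventually stay in a compact set: if $F\in C_c^+(H)$ is at least $2$ on $\operatorname{supp}g\cup\operatorname{supp}h$ and $\omega(F,V)\le1$, they lie in $\operatorname{supp}F$. By Fubini's theorem and left invariance,
$$\lambda^{s(x)}\big(h\,(c\circ s)\big)=\lambda^{s(x)}(h*e)\longrightarrow\lambda^{s(x)}(h),$$
and the same holds for $g$. By (2.1) and (2.2),
$$\lambda^{r(x)}\big(f\,L_x(g*e)\big)=\lambda^{s(x)}\big(g\,L_{\bar x}(f*\check e)\big).$$
The left side tends to $\lambda^{r(x)}(f\,L_xg)$. By Lemma 4.6(i) and (2.2), the right side differs from $\lambda^{s(x)}(h\,(c\circ s))$ by at most $\omega(f,V)\lambda^{s(x)}(g\,(c\circ s))$. It therefore tends to $\lambda^{s(x)}(g\,L_{\bar x}f)$. ∎

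## References

[1] Blanchard É., Déformations de $C^*$-algèbres de Hopf, *Bull. Soc. Math. France* **124** (1996), 141–215.

[2] Chapovsky Yu.A., Existence of an invariant measure on a hypergroup, arXiv:1212.6571.

[3] DeGaetani J., Ghandehari M., On the restriction maps of the Fourier and Fourier–Stieltjes algebras over locally compact groupoids, arXiv:2411.14624.

[4] Deitmar A., On Haar systems for groupoids, *Z. Anal. Anwend.* **37** (2018), 269–275, arXiv:1605.08580.

[5] Holkar R.D., Renault J., Hypergroupoids and $C^*$-algebras, *C. R. Math. Acad. Sci. Paris* **351** (2013), 911–914.

[6] Ishiki Y., The topology of Gromov–Hausdorff space, arXiv:2609.09639.

[7] Jewett R.I., Spaces with an abstract convolution of measures, *Adv. Math.* **18** (1975), 1–101.

[8] Luby M., Nisan N., A parallel approximation algorithm for positive linear programming, in *Proc. 25th ACM Symposium on Theory of Computing*, 1993, 448–457.

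[9] Michael E., Continuous selections. I, *Ann. of Math.* **63** (1956), 361–382.

[10] Renault J., The ideal structure of groupoid crossed product $C^*$-algebras, *J. Operator Theory* **25** (1991), 3–36.

[11] Renault J., Induced representations and hypergroupoids, *SIGMA* **10** (2014), 057, 18 pages, arXiv:1402.0072.

[12] Seda A.K., Haar measures for groupoids, *Proc. Roy. Irish Acad. Sect. A* **76** (1976), 25–36.

[13] Seda A.K., On the continuity of Haar measure on topological groupoids, *Proc. Amer. Math. Soc.* **96** (1986), 115–120.

[14] Spector R., Mesures invariantes sur les hypergroupes, *Trans. Amer. Math. Soc.* **239** (1978), 147–165.

[15] Voit M., Continuous association schemes and hypergroups, arXiv:1708.01177.

[16] Weil A., *L'intégration dans les groupes topologiques et ses applications*, Hermann, Paris, 1940.

[17] Williams D.P., Haar systems on equivalent groupoids, *Proc. Amer. Math. Soc. Ser. B* **3** (2016), 1–8, arXiv:1501.04077.

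[18] Willson B., A fixed point theorem and the existence of a Haar measure for hypergroups satisfying conditions related to amenability, arXiv:1410.1967.
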